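\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\divisor}{div}

\begin{document}

\title[The Landau--Ginzburg virtual cycle in all genus]{A formula for the Landau--Ginzburg virtual cycle in all genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We express the virtual cycle of a hybrid Landau--Ginzburg model, in every genus, through the equivariant class of a cone that does not involve the superpotential. We deduce that the genus-$g$ virtual cycle of a homogeneous singularity of degree at least three, in any number of variables, is an explicit combination, with tautological coefficients, of the cycles in at most $g$ variables. We also evaluate the degree-zero invariants of the hybrid model of two cubics in all genus, and we prove the broad vanishing conjecture of Clader, Janda, and Ruan.
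\end{abstract}

\maketitle

\section{Introduction}

Witten's gauged linear sigma model \cite{W} attaches to a complete intersection two curve-counting theories, one in the geometric phase and one in the Landau--Ginzburg phase. Fan, Jarvis, and Ruan \cite{FJR} defined them mathematically by means of the cosection localization of Kiem and Li \cite{KL}.

The relations among these theories are by now well understood in many cases. Clader, Janda, and Ruan \cite{CJR} determined their dependence on the stability parameter. For the quintic threefold, Guo, Janda, and Ruan \cite{GJR} have proved the Landau--Ginzburg/Calabi--Yau correspondence in all genus, and Chang, Guo, You, and Zhang \cite{CGYZ} have proved the conifold gap. Such theorems reduce the computation of invariants to initial data, and to obtain these data one has to understand the virtual cycle itself.

In genus zero, the Landau--Ginzburg virtual cycle is the Euler class of a vector bundle. In higher genus, the bundle becomes a two-term complex whose cohomology jumps. The equivariant Euler class of this complex has poles in the equivariant parameter, and its constant term is in general not the virtual cycle. In this paper we show that a shift of the torus weights removes both defects, and we use the resulting formula to compute.

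\subsection{Statement of results}

Consider the hybrid model of a nonsingular complete intersection of $N$ hypersurfaces of degree $d$ in $\P(w_1,\ldots,w_M)$. Let $Z$ be its moduli space in any genus and degree, and for any stability parameter. The $i$th coordinate of the weighted projective space gives a complex $[A_i\to B_i]$ of vector bundles on $Z$, and the $p$-fields give a complex $[A_0\to B_0]$. These complexes determine a normal cone $C$, with no reference to the equations.

\begin{theorem}[See Theorem~\ref{thm:formula}]\label{thm:1}
Let $T=\C^*$ act on $A_i$ with weight $w_i$ and on $B_i$ with weight $w_i-d$, where $w_0=0$. Then
\[
\frac{[C]_T}{e_T(A_1\oplus\cdots\oplus A_M)}
\]
is a polynomial in the equivariant parameter, and its constant term is $[Z]^{\vir}$.
\end{theorem}

The cone $C$ is invariant under a torus of rank $M+1$, most of which does not preserve the superpotential. Its equivariant class is therefore a single function that specializes to the virtual cycles of several different models, and we can interpolate between them. Let $\w_M$ be the virtual cycle, on the moduli space of genus-$g$ $d$-spin curves, of a nondegenerate polynomial of degree $d\geq3$ in $M$ variables.

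\begin{theorem}[See Theorem~\ref{thm:reduction}]\label{thm:2}
For $0\leq j\leq g$ and $M\geq j$, the class $\lambda_{g-j}\w_M$ is an explicit linear combination of $\w_0=1,\w_1,\ldots,\w_j$. The coefficients are polynomials in the Hodge classes and in the Chern classes of the derived pushforward of the spin bundle.
\end{theorem}

For $j=g$ no Hodge factor remains, so the theory in any number of variables is reduced to the theories in at most $g$ variables. Up to sign, $\w_1$ is Witten's top Chern class, and $\w_M=\w_1^M$ \cite{CLL}. Thus Witten's class satisfies a monic equation of degree $g+1$ with tautological coefficients.

The same method computes the degree-zero virtual cycle for any two equations of degree $d\geq 3$ in projective space (Theorem~\ref{thm:zero}). For the Calabi--Yau intersection of two cubics, this is the value of the genus-$g$ potential at the Landau--Ginzburg point.

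Finally, we settle the conjecture on which the compact-type state space of \cite{CJR} depends.

\begin{theorem}[See Theorem~\ref{thm:broad}]\label{thm:3}
The broad vanishing conjecture of \cite[Section~2.5]{CJR} holds in the rational Chow groups of $Z$.
\end{theorem}

When $N=1$ and the cohomology sheaves of the complexes are locally free, formulas of the type of Theorem~\ref{thm:1} appear in the work of Polishchuk--Vaintrob \cite{PV} and Chang--Li--Li \cite{CLL}. Theorem~\ref{thm:1} can also be viewed as an analogue of Siebert's formula for the virtual class \cite{S}. A connection between cosection localization and torus localization appears in \cite{AKLPR}. The case $j=0$ of Theorem~\ref{thm:2} is due to Gu\'er\'e \cite{G1}. From him we take the degeneration of a chain polynomial, and the observation that the parameter of the degeneration contributes the Hodge bundle \cite{G1,G2}. Broad vanishing for $r$-spin theory is Polishchuk's theorem \cite{P}. Cohomological theories with broad insertions have been constructed in \cite{FK,KL2}; we do not use them.

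These results fall short of a solution of the quintic threefold. The class $[C]_T$ is not expressed in tautological classes, and for the quintic Theorem~\ref{thm:2} lowers the number of variables without a Hodge factor only when $g\leq4$.

\subsection{Plan of the paper}

Section~\ref{sec:defs} recalls the hybrid model and presents its moduli space as a zero locus. Section~\ref{sec:statements} contains the precise statements. We prove Theorem~\ref{thm:1} in Section~\ref{sec:shift}, carry out the interpolation in Section~\ref{sec:interp}, and prove broad vanishing in Section~\ref{sec:broad}.

\section{Definitions and setup}\label{sec:defs}

We work over $\C$. Chow groups have rational coefficients, and equivariant Chow groups are those of \cite{EG}.

\subsection{The hybrid model}

Fix $d$ and positive integers $w_1,\ldots,w_M$ that are proper divisors of $d$, and put $r_i=d/w_i$. Let
\[
W=\sum_{j=1}^Np_jF_j(x_1,\ldots,x_M),
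\]
where each $F_j$ has weighted degree $d$. We call $W$ \emph{nondegenerate} if its critical locus in $\{p\neq0\}$ is $\{x=0\}$.

An example is the \emph{diagonal} superpotential
\begin{equation}\label{eq:diag}
W=\sum_{i=1}^M\ell_i(p)\,x_i^{r_i},
\end{equation}
where the $\ell_i$ are linear forms, any $N$ or fewer of which are independent. Indeed, at a critical point we have $\ell_i(p)=0$ whenever $x_i\neq0$, so fewer than $N$ of the $x_i$ are nonzero. The equation $\sum x_i^{r_i}\ell_i=0$ then forces $x=0$.

\subsection{Moduli spaces}

Fix a genus $g$, a degree $\beta$, multiplicities $m_1,\ldots,m_n$, and a stability parameter $\epsilon$. Let
\[
Z=Z^\epsilon_{g,\vec m,\beta}
\]
be the proper Deligne--Mumford stack of $\epsilon$-stable Landau--Ginzburg quasimaps \cite{FJR,CJR}. It parameterizes marked orbifold curves with a line bundle $L$ and a section $p$ of $(L^{-d}\otimes\omega_{\log})^{\oplus N}$. This section has finitely many zeros, none of them at a special point. In particular, there are evaluation maps $\ev_k\colon Z\to\P^{N-1}$. We write $H$ for the hyperplane class.

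Let $D$ be a finite-type open substack of the smooth stack of marked orbifold curves with a line bundle. We choose $D$ to contain the image of $Z$ and to satisfy the representability and ampleness conditions in the definition of $\epsilon$-stability. Denote by $\pi$ the universal curve over $D$, by $\Delta_k$ its markings, and by $\cL$ the universal line bundle. Set
\[
\cE_0=(\cL^{-d}\otimes\omega_{\pi,\log})^{\oplus N},\qquad
\cE_i=\cL^{w_i}\Big(-\sum_k\Delta_k\Big)\quad(1\leq i\leq M).
\]
The compact-type moduli space $X$ parameterizes a point of $Z$ together with sections $x_i$ of $\cE_i$ for $1\leq i\leq M$. It contains $Z$ as the locus $x=0$.

\subsection{The normal cone}\label{subsec:cone}

The universal curve is projective over $D$. Hence each $\cE_i$ is a subbundle of a vector bundle $\cA_i$ with $R^1\pi_*\cA_i=0$. Pushing forward $\cA_i\to\cA_i/\cE_i$ gives a resolution by vector bundles,
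\[
R\pi_*\cE_i=[A_i\to B_i]\qquad(0\leq i\leq M).
\]
Write $A_+=\bigoplus_{i\geq1}A_i$, $B_+=\bigoplus_{i\geq1}B_i$, and $B=B_0\oplus B_+$.

The stack $Z$ is open in the kernel of $A_0\to B_0$. Choose an open Deligne--Mumford substack $U_0\subset\Tot(A_0)$ that meets this kernel exactly in $Z$, and let $U$ be the total space of $A_+$ over $U_0$. The differentials define a section $s$ of $B$ on the smooth stack $U$, and its zero locus is $X$. This presents the perfect obstruction theory of $X$ relative to $D$ \cite{CL,CJR}. We put
\[
C=C_{X/U}\subset B|_X\subset\Tot(A_+\oplus B)|_Z.
\]
The cone $C$ does not depend on $W$. It is invariant under the scaling of all of $B$ and, for each $i\geq1$, under the simultaneous scaling of $A_i$ and $B_i$.

If a torus $\TT$ acts on $A_+\oplus B$ and preserves a cycle $C$, we write
\[
[C]_\TT\in A^\TT_*(Z)
\]
for the pullback of its equivariant class along the zero section.

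\subsection{The virtual cycle}

Contraction with $dW$, followed by the trace $R^1\pi_*\omega_\pi\to\O$, defines a cosection
\[
\sigma_W\colon B|_X\to\O_X.
\]
By Serre duality, it is zero exactly where all partial derivatives of $W$ vanish identically on the curve. For nondegenerate $W$, this locus is $Z$. Moreover, $\sigma_W$ then descends to the absolute obstruction sheaf and vanishes on the support of $C$ \cite{FJR,KL}. These last two conditions are linear in $W$, and the nondegenerate superpotentials form a nonempty open set. Hence they hold for every $W$.

Given a cosection $\sigma$ of a bundle $B$ on $X$ with zero locus contained in $Z$, let $B(\sigma)=\{\sigma=0\}\subset\Tot(B)$. Kiem and Li \cite{KL} construct a localized Gysin map
\[
0^!_{B,\sigma}\colon A_*(B(\sigma))\to A_*(Z)
\]
whose pushforward to $X$ is the ordinary Gysin map. It is compatible with flat pullback and with pushforward from closed substacks. If a torus acts and $\sigma$ is invariant, the construction applies equivariantly \cite{CKL}. By definition,
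\[
[Z]^{\vir}=0^!_{B,\sigma_W}[C]
\]
for nondegenerate $W$.

\section{Statement of results}\label{sec:statements}

\subsection{The formula}

Let $T=\C^*$ act trivially on $Z$, and denote its equivariant parameter by $t$. The \emph{shifted action} of $T$ has weight $w_i$ on $A_i$ and weight $w_i-d$ on $B_i$, where $w_0=0$.

\begin{theorem}\label{thm:formula}
For the shifted action, the class
\[
\frac{[C]_T}{e_T(A_+)}\in A_*(Z)[t,t^{-1}]
\]
has no negative powers of $t$, and its constant term is $[Z]^{\vir}$.
\end{theorem}

If $B_i$ is given weight $w_i$ instead, the same quotient is the usual class twisted by the equivariant Euler class of $-R\pi_*\bigoplus_{i\geq1}\cE_i$.

\begin{remark}
In the geometric phase the roles of $x$ and $p$ are exchanged. One scales the $p$-fields with weight one and lowers every weight of $B$ by one. The same proof then computes the pushforward of the cosection-localized class to the space of quasimaps to $\P(w_1,\ldots,w_M)$.
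\end{remark}

\subsection{Reduction of the number of variables}\label{subsec:reduction}

Suppose now that $d\geq3$, that $w_1=\cdots=w_M=1$, and that $\beta=0$. When $N=1$, the stack $Z$ is the smooth moduli stack of $d$-spin curves, which we denote by $S$. Let $\w_M\in A^*(S)$ be the virtual cycle in this case, and set $\w_0=1$.

Let $\mathbb{E}$ be the Hodge bundle, let $\lambda_k=c_k(\mathbb{E})$, and let $\chi$ be the rank of $R\pi_*\cE_1$. The equivariant Euler classes of $\mathbb{E}^\vee$ and of $-R\pi_*\cE_1$ are
\[
\Lambda(u)=\sum_{k=0}^g(-1)^k\lambda_ku^{g-k},\qquad
\mathbf{e}(u)=\sum_{k\geq0}c_k(-R\pi_*\cE_1)\,u^{-\chi-k}.
\]
Put $\rho=1-d$, and for $k\geq0$ define classes $R_{k,j}\in A^*(S)$ by
\[
R_k(u)=\Lambda(-du)\prod_{i=0}^{k-1}\mathbf{e}(\rho^{-i}u)=\sum_jR_{k,j}\,u^j.
\]
These classes are tautological, by the formulas of Mumford and Chiodo \cite{Ch}.

\begin{theorem}\label{thm:reduction}
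For $0\leq j\leq g$ and $M\geq j$,
\[
(-1)^gd^j\,\lambda_{g-j}\,\w_M=\sum_{a=0}^j\Bigg(\prod_{\substack{0\leq i\leq j\\ i\neq a}}\frac{\rho^M-\rho^i}{\rho^a-\rho^i}\Bigg)R_{M-a,j}\,\w_a.
\]
\end{theorem}

\subsection{Degree zero}

Keep these assumptions, but take $N=2$. The weighted projective line $\P(d,d)$ carries a line bundle $\O(1)$ of class $H/d$. Tensoring the spin bundle with $\O(-1)$ defines a morphism
\[
\nu\colon S\times\P(d,d)\to Z.
\]
It is the base change of $\P(d,d)\to\P^1$, so it is a $\mu_d$-gerbe.

\begin{theorem}\label{thm:zero}
Let $M\geq2$, and set
\[
\gamma=\rho^{M-1}\big(R_{M,1}-\w_1R_{M-1,1}\big),\qquad
\delta=\frac{\rho R_{M,1}-\w_1R_{M-1,1}-\rho\gamma}{d^2}.
\]
Then
\[
\nu^*[Z]^{\vir}=R_{M,0}+\Big(2\delta-\frac Md\gamma\Big)H.
\]
In particular, for two cubics in $\P^5$ and $g\geq2$, the degree-zero invariant without insertions is
\begin{equation}\label{eq:33}
\deg[Z]^{\vir}=\int_S\Big(\frac{148}{3}R_{6,1}-50\,\w_1R_{5,1}\Big).
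\end{equation}
\end{theorem}

The right side of \eqref{eq:33} is linear in Witten's $3$-spin class, so it can be evaluated by the methods of \cite{Ch,CZ,FSZ}.

\subsection{Broad vanishing}

We return to the general hybrid model, with $n\geq1$. Let $f$ be the number of indices $i$ for which $w_im_1$ is an integer.

\begin{theorem}\label{thm:broad}
If $f\geq N$, then $[Z]^{\vir}=0$. If $f<N$, then for any linear subspace $\Pi\subset\P^{N-1}$ of codimension $f$, the class $[Z]^{\vir}$ is pushed forward from $\ev_1^{-1}(\Pi)$.
\end{theorem}

In the sector of multiplicity $m_1$, the normal bundle of the zero section has Euler class a nonzero multiple of $H^f$. A class $\phi$ annihilated by this Euler class is therefore divisible by $H^{\max(N-f,0)}$, and Theorem~\ref{thm:broad} gives
\[
\ev_1^*(\phi)\cap[Z]^{\vir}=0.
\]
This is the broad vanishing conjecture. As shown in \cite[Section~2.5]{CJR}, it implies that the correlators are well defined on the compact-type state space.

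\section{The shifted action}\label{sec:shift}

\subsection{Proof of Theorem~\ref{thm:formula}}

The following observation is used several times.

\begin{lemma}\label{lem:key}
Let a torus $\TT$ act on a Deligne--Mumford stack $Z$ of finite type and on vector bundles $A_+$ and $B$ over $Z$. Let $X\subset\Tot(A_+)$ be an invariant closed substack containing the zero section. Let $\sigma\colon B|_X\to\O_X$ be an invariant cosection whose zero locus is contained in $Z$. Then, for every invariant cycle $C$ on $B(\sigma)$,
\[
[C]_\TT=e_\TT(A_+)\cap0^!_{B,\sigma}[C]\quad\text{in }A_*^\TT(Z).
\]
\end{lemma}

\begin{proof}
Let $\iota\colon Z\to\Tot(A_+)$ be the zero section. The pushforward of the localized Gysin map is the ordinary one, so
\[
\iota_*0^!_{B,\sigma}[C]=0^!_B[C]
\]
in $A_*^\TT(\Tot(A_+))$. Now apply $\iota^!$ and the self-intersection formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
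First let $T$ act with weight $w_i$ on both $A_i$ and $B_i$. This action preserves $C$. Since $W$ has weighted degree $d$, the function $\sigma_W$ on $B|_X$ is homogeneous of weight $d$.

The shifted action differs from this one by scaling the fibers of $B$ with weight $-d$. It still preserves $C$, because $C$ is a cone. It leaves $\sigma_W$ invariant, because $\sigma_W$ is linear on the fibers. Hence $0^!_{B,\sigma_W}[C]$ is defined in $A_*^T(Z)=A_*(Z)[t]$, and its value at $t=0$ is $[Z]^{\vir}$.

The weights $w_1,\ldots,w_M$ are nonzero, so $e_T(A_+)$ is invertible on $A_*(Z)[t,t^{-1}]$. The theorem now follows from Lemma~\ref{lem:key}.
\end{proof}

\subsection{The cone in degree zero}

Suppose that $\beta=0$. Then $L^{-d}\otimes\omega_{\log}$ is trivial on each curve, and $p$ defines a constant map to $\P^{N-1}$. Thus $Z$ is a smooth fibration over $\P^{N-1}$ with fiber $S$. Let
\[
C_+\subset\Tot(A_+\oplus B_+)|_Z
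\]
be the normal cone of $X$ in the smooth stack $\Tot(A_+)|_Z$.

\begin{lemma}\label{lem:excess}
For the shifted action,
\[
[C]_T=e_T(\mathbb{E}^\vee\otimes T_{\P^{N-1}})\cap[C_+]_T,
\]
where $\mathbb{E}^\vee\otimes T_{\P^{N-1}}$ has weight $-d$.
\end{lemma}

\begin{proof}
The normal bundle $\mathcal{N}$ of $Z$ in $U_0$ is a subbundle of $B_0|_Z$. The quotient is the cokernel of the map $H^1(\O)\to H^1(\cE_0)$ given by multiplication by $p$. By the Euler sequence, it is $\mathbb{E}^\vee\otimes T_{\P^{N-1}}$. Since $C$ lies in $B_+\oplus\mathcal{N}$, its class in $B$ is the product of its class in $B_+\oplus\mathcal{N}$ with the Euler class of this quotient.

\'Etale locally, $U$ is the product of $\Tot(A_+)|_Z$ with an affine space, and $X$ lies in the first factor. Hence $C$ is locally the product of $C_+$ with the fiber of $\mathcal{N}$, compatibly with the projection to $\mathcal{N}$. The pullback of $[C]$ along $B_+\subset B_+\oplus\mathcal{N}$ is therefore $[C_+]$.
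\end{proof}

\section{Proof of Theorems~\ref{thm:reduction} and \ref{thm:zero}}\label{sec:interp}

We use the notation of Section~\ref{subsec:reduction}. Choose the same resolution for $\cE_1,\ldots,\cE_M$. After passing to a direct summand, we may assume that the scalar automorphisms of $L$ act on it with weight one.

\subsection{A universal function}

Let $C_+$ be the cone over $S$ obtained for $N=1$. Let $\TT=(\C^*)^{M+1}$, with equivariant parameters $u_1,\ldots,u_M,z$, act on $A_i$ with weight $u_i$ and on $B_i$ with weight $u_i-z$. Define
\[
G(u_1,\ldots,u_M;z)=\frac{[C_+]_\TT}{e_\TT(A_+)}\in A^*(S)[u_1^{\pm1},\ldots,u_M^{\pm1},z].
\]
It is symmetric in the $u_i$. Expanding in powers of $v_1,\ldots,v_M$ and $b$, set
\[
\Xi(v;b)=\Lambda(b-dt)\,G(t+v_1,\ldots,t+v_M;dt)\in A^*(S)[t^{\pm1}][[v_1,\ldots,v_M,b]].
\]
Let $\Xi_j(v;b)$ be the coefficient of $t^0$ in the part of $\Xi$ that has degree $j$ in $(v,b)$. It is a homogeneous polynomial of degree $j$ with coefficients in $A^*(S)$, and it is symmetric in $v$.

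\begin{lemma}\label{lem:values}
For $0\leq k\leq M$ and $j\geq0$,
\[
\Xi_j\big(1,\rho^{-1},\ldots,\rho^{1-k},0,\ldots,0;\,-d\big)=R_{k,j}\,\w_{M-k}.
\]
\end{lemma}

\begin{proof}
Introduce a parameter $y\in\mathbb{A}^1$ and consider
\[
W_y=yx_1^d+x_1x_2^{d-1}+\cdots+x_{k-1}x_k^{d-1}+x_{k+1}^d+\cdots+x_M^d.
\]
When $k=0$, this means the Fermat polynomial, which does not involve $y$. As a function of $(x,y)$, the polynomial $W_y$ has critical locus $\{x=0\}$. Indeed, the derivative in $y$ forces $x_1=0$. The derivatives in $x_1,\ldots,x_{k-1}$ then force $x_2=\cdots=x_k=0$ in turn, and the Fermat terms force the remaining coordinates to vanish.

Over $X\times\mathbb{A}^1$, take the obstruction bundle $B_+\oplus\mathbb{E}^\vee$ and the cone $C_+\times\mathbb{A}^1$, placed in the first summand. Define a cosection $\sigma$ as $\sigma_{W_y}$ on $B_+$, and on $\mathbb{E}^\vee=R^1\pi_*\O$ as the pairing with the differential $\partial W_y/\partial y\in H^0(\omega)$. It descends to the absolute obstruction sheaf and vanishes on the cone, because this holds for each $\sigma_{W_y}$. By the preceding paragraph, its zero locus is $S\times\mathbb{A}^1$.

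Let a second torus $T'=\C^*$ act with weight $\rho^{1-i}u$ on $A_i$ and $B_i$ for $i\leq k$, trivially on $A_i$ and $B_i$ for $i>k$, and with weight $-du$ on $\mathbb{A}^1$ and $\mathbb{E}^\vee$. Here $u$ is a multiple of the equivariant parameter, chosen so that all weights are integral. Since $\rho=1-d$, every monomial of $W_y$ is invariant, and so is $\sigma$. Let $T$ act by the shifted action, trivially on $\mathbb{A}^1$ and with weight $-d$ on $\mathbb{E}^\vee$. Then $\sigma$ is invariant under $T\times T'$, and we obtain a class
\[
Q(t,u)=0^!_{B_+\oplus\mathbb{E}^\vee,\sigma}[C_+\times\mathbb{A}^1]\in A_*^{T\times T'}(S\times\mathbb{A}^1)=A^*(S)[t,u].
\]

We compute $Q$ in two ways. First, Lemma~\ref{lem:key} gives
\begin{equation}\label{eq:Q1}
Q(t,u)=\Xi\big(u,\rho^{-1}u,\ldots,\rho^{1-k}u,0,\ldots,0;\,-du\big)
\end{equation}
in $A^*(S)[t^{\pm1}][[u]]$.

Second, the action of $T'$ is not shifted, so $Q(0,u)$ is an ordinary equivariant cosection-localized virtual class. By the localization theorem of Chang--Kiem--Li \cite{CKL}, it is the pushforward of the cosection-localized class of the fixed locus, divided by the Euler class of the virtual normal bundle. The fixed locus is $\{y=x_1=\cdots=x_k=0\}$, and its class is $\w_{M-k}$. The inverse Euler class of its virtual normal bundle is
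\[
\frac{\Lambda(-du)}{-du}\prod_{i=1}^k\mathbf{e}(\rho^{1-i}u).
\]
Pushforward from $S\times\{0\}$ to $S\times\mathbb{A}^1$ is multiplication by $-du$. Therefore
\begin{equation}\label{eq:Q2}
Q(0,u)=R_k(u)\,\w_{M-k}.
\end{equation}
The lemma follows by comparing the coefficients of $t^0u^j$ in \eqref{eq:Q1} and \eqref{eq:Q2}.
\end{proof}

\subsection{Interpolation}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Write $\Xi_j(v;-d)$ as a polynomial in the power sums of $v$. At the point that appears in Lemma~\ref{lem:values}, the $m$th power sum is
\[
\frac{1-\rho^{-km}}{1-\rho^{-m}}.
\]
The denominator is nonzero because $|\rho|\geq2$. Putting $a=M-k$, we see that this is a polynomial of degree $m$ in $\rho^a$, with coefficients independent of $a$. Hence there is a polynomial $P_j$ of degree at most $j$, with coefficients in $A^*(S)$, such that
\[
P_j(\rho^a)=R_{M-a,j}\,\w_a\qquad(0\leq a\leq M).
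\]
Lagrange interpolation expresses $P_j(\rho^M)$ through the values at the distinct points $1,\rho,\ldots,\rho^j$. Since $R_{0,j}=(-1)^gd^j\lambda_{g-j}$, this is the stated formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Under $\nu$, the resolutions of $R\pi_*\cE_i$ for $i\geq1$ become the tensor products of the resolutions on $S$ with $\O(-1)$. In the equivariant class of the cone, this twist replaces $u_i$ by $u_i-H/d$. By Theorem~\ref{thm:formula} and Lemma~\ref{lem:excess}, the class $\nu^*[Z]^{\vir}$ is therefore the coefficient of $t^0$ in
\[
\Lambda(2H-dt)\,G(t-H/d,\ldots,t-H/d;dt).
\]
By symmetry, we can write $\Xi_1=\gamma\,(v_1+\cdots+v_M)+\delta\,b$ for some classes $\gamma$ and $\delta$. As $H^2=0$, we obtain
\[
\nu^*[Z]^{\vir}=\Xi_0+\Big(2\delta-\frac Md\gamma\Big)H.
\]
Lemma~\ref{lem:values} gives $\Xi_0=R_{M,0}$ and
\[
R_{k,1}\,\w_{M-k}=-\frac{\rho}{d}\,(1-\rho^{-k})\,\gamma-d\,\delta.
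\]
Solving the two equations with $k=M$ and $k=M-1$ yields the stated values of $\gamma$ and $\delta$.

For $d=3$ and $M=6$, these values are
\[
\gamma=-32\,(R_{6,1}-\w_1R_{5,1}),\qquad\delta=-\frac{22}{3}R_{6,1}+7\,\w_1R_{5,1}.
\]
Both the degree of $\nu$ and the integral of $H$ over $\P(d,d)$ equal $1/d$, so \eqref{eq:33} follows.
\end{proof}

\begin{remark}
As a check, take two cubics with $g=1$ and one marking of multiplicity $1/3$. A genus-one curve has nine spin structures. For eight of them, $R\pi_*\cE_1=0$ and $\w_1=1$. For the ninth, $R^0\pi_*\cE_1$ and $R^1\pi_*\cE_1$ are line bundles of classes $\lambda_1/3$ and $-2\lambda_1/3$, and Theorem~\ref{thm:formula} gives $\w_1=-2$. In both cases $R_{k,1}=-3$, so the coefficient of $H$ is $2$ in the first case and $-448$ in the second. Each spin structure has three automorphisms, and
\[
\tfrac13\,(8\cdot2-448)=-144
\]
is the Euler characteristic of the intersection of two cubics in $\P^5$.
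\end{remark}

\section{Proof of Theorem~\ref{thm:broad}}\label{sec:broad}

Number the coordinates so that $w_im_1$ is an integer exactly for $i\leq f$. By Theorem~\ref{thm:formula}, the virtual cycle does not depend on $W$. We take $W$ to be diagonal, as in \eqref{eq:diag}. If $f<N$, we choose the linear forms so that $\Pi=\{\ell_1=\cdots=\ell_f=0\}$.

\subsection{Freeing the first marking}

Put $\cE_0'=\cE_0$ and $\cE_i'=\cE_i(\Delta_1)$ for $i\geq1$, and let $\cE'=\bigoplus_i\cE'_i$. Summand by summand, choose an exact sequence of vector bundles
\[
0\to\cE'\to\cA\to\cB\to0
\]
with $R^1\pi_*\cA(-\Delta_1)=0$. Let $\cA'$ be the kernel of $\cA\to\cB|_{\Delta_1}$. There are exact sequences
\[
0\to\cE'\to\cA'\to\cB(-\Delta_1)\to0,\qquad
0\to\cA(-\Delta_1)\to\cA'\to\cE'|_{\Delta_1}\to0.
\]
Set $A'=\pi_*\cA'$ and $B=\pi_*\cB(-\Delta_1)$. Then $[A'\to B]$ is a resolution of $R\pi_*\cE'$, and the evaluation map
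\[
A'\to\pi_*(\cE'|_{\Delta_1})
\]
is surjective. Denote its components by $\bar p,\bar x_1,\ldots,\bar x_f$. The summands with $i>f$ do not contribute, since the isotropy group at the marking acts nontrivially on them.

Using this resolution, form $U'$, the section $s$, and its zero locus $X'$ as in Section~\ref{subsec:cone}. We may assume that $\bar p\neq0$ on $U'$. The stack $X'$ differs from $X$ in that the sections $x_i$ need not vanish at the first marking. The substack $\{\bar x_1=\cdots=\bar x_f=0\}$ of $U'$ is a presentation of $X$ of the kind used before.

Over $X'$, contraction with $dW$ maps $\cE'(-\Delta_1)$ to $\omega_\pi$. We obtain a cosection
\[
\sigma\colon B|_{X'}\to R^1\pi_*\cE'(-\Delta_1)\to\O_{X'}.
\]
It restricts to $\sigma_W$ on $X$. It is invariant for the shifted action, and by Serre duality its zero locus is $Z$. However, it need not vanish on the normal cone of $X'$. The failure is measured by the function
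\[
\overline W=\sum_{i=1}^f\ell_i(\bar p)\,\bar x_i^{r_i}
\]
on $U'$, where we use the trivialization of $\omega_{\pi,\log}|_{\Delta_1}$ by the residue.

\begin{lemma}\label{lem:residue}
Let $I$ be the ideal of $X'$ in $U'$. Then $\overline W\in I$, and its class in $I/I^2$ is a nonzero constant multiple of $\sigma(s)$.
\end{lemma}

\begin{proof}
Put $J=I/I^2$, and work over the substack of $U'$ defined by $I^2$. The tautological section $a$ of $\cA'$ maps to the section $s$ of $\cB(-\Delta_1)\otimes J$. On an affine cover of the coarse curve, lift $s$ to sections $a_\alpha$ of $\cA(-\Delta_1)\otimes J$.

The sections $\varphi_\alpha=a-a_\alpha$ lie in $\cE'$, and their value along $\Delta_1$ is $(\bar p,\bar x)$. The differences $\varphi_\alpha-\varphi_\beta$ form a cocycle with values in $\cE'(-\Delta_1)\otimes J$. Up to sign, it represents the image of $s$ under the connecting homomorphism.

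Each $W(\varphi_\alpha)$ is a section of $\omega_\pi(\Delta_1)$ with residue $\overline W$. Since $J^2=0$,
\[
W(\varphi_\alpha)-W(\varphi_\beta)=dW(\varphi_\alpha-\varphi_\beta).
\]
Hence the connecting homomorphism of
\[
0\to\omega_\pi\to\omega_\pi(\Delta_1)\to\O_{\Delta_1}\to0,
\]
followed by the trace, sends $\overline W$ to $\pm\sigma(s)$. By the residue theorem, this composition is multiplication by a nonzero constant.
\end{proof}

\subsection{A relation between localized classes}

For an integral closed substack $V\subset U'$, let $C_V\subset B|_{X'}$ be the normal cone of $V\cap X'$ in $V$. If $\overline W$ vanishes on $V$, then Lemma~\ref{lem:residue} shows that $\sigma$ vanishes on $C_V$. In this case we define
\[
\Phi(V)=0^!_{B,\sigma}[C_V]\in A_*(Z).
\]
This class is pushed forward from $V\cap Z$. We extend $\Phi$ linearly to cycles on $\{\overline W=0\}$.

\begin{lemma}\label{lem:div}
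Let $V\subset U'$ be a $T$-invariant integral closed substack on which $\overline W$ is not identically zero. Then
\[
\Phi\big(\divisor(\overline W|_V)\big)=0.
\]
\end{lemma}

\begin{proof}
Let $\Gamma_V\subset B|_V\times\mathbb{A}^1$ be the closure of the locus
\[
\{(\tau^{-1}s(\xi),\tau)\mid\xi\in V,\ \tau\neq0\}.
\]
This is the deformation to the normal cone, and its fiber over $\tau=0$ is $C_V$. It is invariant for the shifted action if $T$ acts on $\mathbb{A}^1$ with weight $d$.

By Lemma~\ref{lem:residue}, the function $h=\overline W/\tau$ is regular on $\Gamma_V$, and it restricts to a nonzero multiple of $\sigma$ on $C_V$. Write $\divisor(\overline W|_V)=\sum_\alpha n_\alpha[V_\alpha]$. Then
\[
\divisor(h)=\sum_\alpha n_\alpha[\Gamma_{V_\alpha}]+[C'],
\]
where $C'$ is a combination of components of $C_V$ on which $\sigma$ vanishes.

Both $\overline W$ and $\tau$ have weight $d$. Hence $h$ is invariant, and its divisor is zero in $A_*^T(\Gamma_V)$. The divisor $\{\tau=0\}$ has equivariant class $dt$, and intersecting with it gives
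\[
\sum_\alpha n_\alpha[C_{V_\alpha}]_T+dt\,[C']_T=0.
\]
All the cycles in this equation lie in $B(\sigma)$. We may therefore apply Lemma~\ref{lem:key} and cancel $e_T(A'_+)$, obtaining
\[
\sum_\alpha n_\alpha\,0^!_{B,\sigma}[C_{V_\alpha}]+dt\,0^!_{B,\sigma}[C']=0
\]
in $A_*(Z)[t]$. Now set $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:broad}]
For $0\leq k\leq\min(f,N)$, let
\[
V_k=\{\ell_1(\bar p)=\cdots=\ell_k(\bar p)=0,\ \ \bar x_{k+1}=\cdots=\bar x_f=0\}\subset U'.
\]
These substacks are smooth, because the evaluation map is surjective. The function $\overline W$ vanishes on each of them, and $\Phi(V_0)=[Z]^{\vir}$.

For $k\geq1$, consider the smooth invariant substack
\[
\{\ell_1(\bar p)=\cdots=\ell_{k-1}(\bar p)=0,\ \ \bar x_{k+1}=\cdots=\bar x_f=0\}.
\]
On it we have $\overline W=\ell_k(\bar p)\,\bar x_k^{r_k}$, whose divisor is $[V_k]+r_k[V_{k-1}]$. Applying Lemma~\ref{lem:div} to each connected component gives $\Phi(V_k)=-r_k\Phi(V_{k-1})$. Therefore
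\[
[Z]^{\vir}=\frac{(-1)^k}{r_1\cdots r_k}\,\Phi(V_k).
\]
If $f\geq N$, take $k=N$. The stack $V_N$ is empty, since $\bar p\neq0$, so the virtual cycle vanishes. If $f<N$, take $k=f$. The right side is then pushed forward from $V_f\cap Z=\ev_1^{-1}(\Pi)$.
\end{proof}

\end{document}
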